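# Steiner tree approximation below ln 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that iterative randomized rounding approximates the Steiner tree problem in general graphs within ln 4 − 1/384 + ε. We also prove that the hypergraphic (partition) relaxation has integrality gap at most ln 4 − 1/384. The best previous bounds were ln 4 + ε and ln 4. For quasi-bipartite graphs we improve the approximation ratio from 73/60 to 1.205 + ε.

## 1. Previous work and results

We are given a connected graph G = (V,E), edge costs c ≥ 0, and terminals R ⊆ V. Let opt be the minimum cost of a tree containing R. The instance is *b-quasi-bipartite* if every component of G − R has at most b vertices.

Könemann, Pritchard and Tan [KPT] introduced a partition relaxation for this problem. Their main theorem bounds the ratio of the Robins–Zelikovsky algorithm as a function of b. The strongest later results we know of are these:

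- Byrka, Grandoni, Rothvoß and Sanità [BGRS] obtained ln 4 + ε in general and 73/60 + ε for b = 1.
- Goemans, Olver, Rothvoß and Zenklusen [GORZ] proved the corresponding integrality gap bounds, ln 4 and 73/60.
- Traub and Zenklusen [TZ] obtained ln 4 + ε by local search.
- Hyatt-Denesik, Jabal Ameli and Sanità [HJS] obtained 991/732 + ε when G − R has maximum degree two. This covers b ≤ 3.

See [PT] for a recent account. Put

α = ln 4 − 1/384 < 1.3837.

**Theorem 1.** For every fixed ε > 0, a randomized polynomial-time algorithm finds, in any graph, a Steiner tree of expected cost at most (α+ε)·opt. Moreover, the hypergraphic relaxation has integrality gap at most α.

**Theorem 2.** On b-quasi-bipartite graphs, the approximation ratio can be improved to 1.205 + ε for b = 1, and to 647/480 + ε for b ≤ 4.

The table compares the ratios, omitting ε.

| Instances | [KPT] | Best previously stated | This paper |
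|---|---|---|---|
| b = 1 | 1.279 | 73/60 ≈ 1.2167 | 1.205 |
| b = 2, 3 | 1 + 1/e | 991/732 ≈ 1.3538 | 1.348 |
| b = 4 | 1 + 1/e | 1 + 1/e ≈ 1.3679 | 1.348 |
| b ≥ 5, and all graphs | 1 + ½ ln(3 − 2/b) | ln 4 ≈ 1.3863 | 1.3837 |

Theorem 1 is the main result. The case b = 1 uses a second, independent idea. The bound for b ≤ 4 is a routine use of the method of [BGRS], included to complete the table.

**Idea of Theorem 1.** The ln 4 analyses fix a *witness tree* and track a harmonic potential while its edges are deleted. We leave parts of the witness tree undecided until a deletion reaches them. Deciding late saves potential. The difficulty is that one contraction may delete several witness edges in a correlated way, which can cancel the saving. Section 5 shows that the concavity of the harmonic numbers makes up for this.

The algorithm, witness trees and random marking are from [BGRS]. The harmonic potential is used in [GORZ, TZ]. Deriving an integrality gap from a potential minimizer follows [TZ].

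We write H(n) = 1 + 1/2 + … + 1/n, with H(0) = 0.

## 2. The relaxation and the algorithm

A *hypertree* on a finite set N is a family of subsets, each of size at least two, whose element–set incidence graph is a tree. A *fractional hypertree* on N is a vector x ≥ 0, indexed by the nonempty subsets of N, such that

$$\sum_C x_C\,(|C\cap S|-1)^+\le |S|-1\quad(\emptyset\ne S\subseteq N),\qquad\text{with equality for }S=N. \tag{1}$$

For C ⊆ R, let c(C) be the minimum cost of a tree containing C. The *hypergraphic relaxation* minimizes Σ c(C)x_C over fractional hypertrees on R. Pricing C as a full component instead can only increase the optimum. That version has the same value as the relaxations of [KPT] and [BGRS]; see [CKP].

For a partition π of R, contract each class of π. Write R/π for the new terminal set and opt(π) for the new optimum. For C ⊆ R/π, let π∨C be the partition obtained by merging the classes in C. Let π₀ be the partition into singletons.

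Let LP_k(π) be the relaxation of the contracted instance, restricted to sets with 2 ≤ |C| ≤ k. For fixed k it is solvable in polynomial time, because separating (1) is submodular minimization. By the theorem of Borchers and Du [BD], its value is at most ρ_k·opt(π), where ρ_k = 1 + 1/⌊log₂ k⌋.

**Algorithm IRR** [BGRS]. Start with π = π₀. While π has more than one class:

1. Compute an optimal solution x of LP_k(π).
2. Sample C with probability proportional to x_C.
3. Buy a cheapest tree containing C in the contracted graph, and replace π by π∨C.

There are at most |R| − 1 rounds, and the bought edges connect R.

We need a form of the bridge lemma of [BGRS] for hypertrees. Given x and a random variable ξ whose law depends on C, define

rate(ξ) = Σ_C x_C · E[ξ | C].

The rate of an event is the rate of its indicator.

**Lemma 3.** Let 𝒬 be a hypertree on N and x a fractional hypertree on N. To each C with x_C > 0 we can assign jointly random nonempty sets A_Q ⊆ Q, for Q ∈ 𝒬, such that:

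(i) For each Q, the vector x^Q given by x^Q_A = rate(A_Q = A) is a fractional hypertree on Q.

(ii) Σ_Q (|A_Q| − 1) = |C| − 1.

(iii) Suppose that for every Q, a family F_Q of subsets of Q together with A_Q connects Q. Then all the F_Q together with C connect N.

*Proof.* We use induction on |𝒬|. If 𝒬 = {N}, take A_N = C. Otherwise split 𝒬 into two smaller hypertrees, on sets N₁ and N₂ with N₁ ∩ N₂ = {t}.

We first orient x, as in the known equivalence between the undirected and directed relaxations. Put

d_v = Σ_{C∋v} x_C − 1 + [v = t].

Subtracting (1) for N − v from the equality for N shows that d_v ≥ 0. The equality gives Σ_v d_v = Σ_C x_C. For nonempty S, (1) gives

$$\sum_{v\in S}d_v\le\sum_Cx_C|C\cap S|-|S|+1\le\sum_{C\cap S\neq\emptyset}x_C .$$

By the fractional Hall theorem, there is a random head h ∈ C with rate(h = v) = d_v for all v. Hence B = C − h never contains t, and it contains each other element at rate 1.

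Let h_i = h if h ∈ N_i, and h_i = t otherwise. Put C_i = (B ∩ N_i) ∪ {h_i}. Consider S ⊆ N_i.

- If t ∉ S, then C_i ∩ S = C ∩ S.
- If t ∈ S, then (|C_i ∩ S| − 1)⁺ ≤ |B ∩ S|, with equality when S = N_i. The right side has rate |S| − 1.

So the rates of the sets C_i form a fractional hypertree on N_i. Applying induction on both sides gives (i). Property (ii) follows from (|C₁| − 1) + (|C₂| − 1) = |B|.

For (iii), suppose h ∈ N₁. Then C₁ ⊆ C, so all of N₁, including t, is connected to C. Since C₂ ⊆ C ∪ {t}, so is all of N₂. ∎

When Q is a pair, we say that Q is *deleted* if A_Q = Q. By (i), **each pair is deleted at rate exactly 1**.

## 3. A potential with deferred choices

### Schemes and gadgets

A *scheme* is a rooted tree with at most 4|R| + 3 leaves, together with a map from its nodes to V. The root and the leaves must map to terminals. The map need not be injective. The length c_e of a scheme edge is the distance in G between the images of its ends.

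Each node has type P, T or M, subject to these rules:

- The root and all leaves have type P. The root has one child, of type T.
- Every other P-node has one P-child and one T-child.
- Every T-node has two M-children. Every M-node has two P-children.

For a P-node y, let end(y) be the node reached by moving to a P-child as long as possible. It is a leaf or the root.

Each T-node v defines a *gadget*. Let y be the parent of v, let u₁, u₂ be its children, and let y_{i1}, y_{i2} be the children of u_i. The five *ports* of the gadget are z = end(y) and a_{ij} = end(y_{ij}).

```
            y ..... z
            |
            v
         /     \
       u1       u2
      /  \     /  \
    y11  y12 y21  y22
     :    :   :    :
    a11  a12 a21  a22
```

The *leg* L_{ij} is the path from u_i to a_{ij}. Let ℓ_{ij} be the length of its first edge, and let m_i be the length of vu_i. The *block* of the gadget consists of yv, vu₁, vu₂ and the four legs. The blocks partition the edges of the scheme. Contracting the P–P edges shows that the port sets of the gadgets connect the root and all the leaves.

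A *setting* of the gadget is a pair (σ,s), with σ = (σ₁,σ₂) ∈ {1,2}² and s ∈ {1,2}. It defines four *links*, which form a spanning tree on the ports:

$$U_1=a_{11}a_{12},\qquad U_2=a_{21}a_{22},\qquad W=a_{1\sigma_1}a_{2\sigma_2},\qquad Z=z\,a_{s\sigma_s}.$$

A link *uses* the edges of the scheme path between its ends. Only Z can use edges outside the block. It does so along the path from y to z, which does not depend on the setting.

### Configurations

A *configuration* is a finite disjoint union of schemes in which each gadget is in one of two states.

- A *closed* gadget has a setting, and some subset of its four links is *present*.
- An *open* gadget has no setting yet. For the other blocks, its link Z counts as present.

The configuration is *π-feasible* if the port sets of the open gadgets and the present links of the closed gadgets, mapped to R/π, connect R/π.

For an edge e of a block, let p_e be the number of present Z-links of other gadgets that use e. Note that p_e = 0 on yv, on vu₁ and vu₂, and on the first edge of each leg.

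For a closed gadget, the *load* n_e is p_e plus the number of the gadget's own present links that use e. The potential of its block is Σ_e c_e H(n_e).

For an open gadget, let Φ(σ,s) be the potential its block would have if the gadget were closed with setting (σ,s) and all four links present. The potential of the open block is

$$\frac18\sum_{\sigma,s}\Phi(\sigma,s)-\beta,\qquad\text{where }\ \beta=\frac{\ell_{11}+\ell_{12}+\ell_{21}+\ell_{22}}{96}.$$

The potential Ψ of a configuration is the sum of its block potentials, each of which is nonnegative. A block's potential depends on the other gadgets only through which of their Z-links are present.

Let Ψ\*(π) be the minimum potential of a π-feasible configuration. The minimum exists, because there are finitely many schemes with states and repeating one is useless. Feasible configurations exist by the next lemma.

**Lemma 4.** For every C ⊆ R with |C| ≥ 2, there is a scheme whose root and leaves map onto C and whose potential, with all gadgets open, is at most α·c(C).

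*Proof.* Root a cheapest tree containing C at some t₀ ∈ C. Attach a zero-length pendant copy of each terminal in C, and prune all other leaves. Suppress nodes with one child. Split nodes with more than two children using zero-length edges. This gives a full binary tree K of length at most c(C). Its root maps to t₀, and its leaves correspond to C.

Give the root of K type T, M or P with probabilities 1/4, 1/4, 1/2. Propagate types downward, with each internal P-node choosing its P-child by a fair coin. Along a fixed downward path, T is followed by M, M is followed by P, and P is followed by P or T with equal probability. The initial distribution is stationary for this chain. So every node of K has type M with probability 1/4.

Complete K to a scheme using zero-length edges, as follows.

1. If the top node has type P, give it an M-parent and a P-sibling.
2. If the top node now has type M, give it a T-parent and an M-sibling.
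3. Put the scheme root above the top node.
4. Extend each leaf of type M by one level, and each leaf of type T by two levels.

Nodes added in steps 1–3 map to t₀. Nodes added in step 4 map to the same terminal as the leaf they extend. There are at most 4|C| + 3 leaves.

An edge is the first edge of a leg exactly when its upper end has type M. Hence the expected sum of all the terms β is c(K)/384.

Next give every gadget an independent uniform setting, with all links present. *Mark* all P–P edges, and in each gadget mark vu_s, u₁y_{1σ₁} and u₂y_{2σ₂}. Then each internal node other than the root marks one child edge by an independent fair coin. The links correspond to the unmarked edges: each link uses one unmarked edge, together with the marked paths descending from its two ends.

Fix an edge e of K. Let q ≥ 0 be the number of consecutive marked edges going upward, starting with e itself. Then n_e = q + 1 and Pr[q ≥ i] ≤ 2^{−i}. Therefore

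$$\mathbb E\,H(n_e)\le\sum_{i\ge0}\frac{2^{-i}}{i+1}=\ln4 .$$

So the expected potential of the all-open scheme is at most α·c(K). Some choice of types attains this bound. ∎

## 4. Proof of Theorem 1

**Lemma 5.** For every partition π with at least two classes and every fractional hypertree x on R/π,

$$\sum_C x_C\,\bigl(\Psi^*(\pi)-\Psi^*(\pi\vee C)\bigr)\ \ge\ \mathrm{opt}(\pi).$$

*Proof of Theorem 1 from Lemma 5.* A round of IRR has expected cost at most ρ_k·opt(π)/Σ_C x_C. By Lemma 5, this is at most ρ_k times the expected decrease of Ψ\* in that round. So the total expected cost is at most ρ_k Ψ\*(π₀). Lemma 4 with C = R gives Ψ\*(π₀) ≤ α·opt. Choosing k large proves the first claim.

For the gap, let x be any fractional hypertree on R. Adding the scheme of Lemma 4 for C to a (π₀∨C)-feasible configuration gives a π₀-feasible one. Hence Ψ\*(π₀) − Ψ\*(π₀∨C) ≤ α·c(C). Lemma 5 now gives opt ≤ α Σ_C x_C c(C). ∎

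*Proof of Lemma 5.* Fix a π-feasible configuration of minimum potential. Its *objects* are the port sets of the open gadgets and the present links of the closed gadgets.

**Obtaining a hypertree.** Form the bipartite incidence multigraph between the objects and R/π, with one edge for each port of each object. It is connected, so choose a spanning tree in it. Redirect each edge outside that tree from its class to a new dummy copy of that class. The objects now form a hypertree on the classes and the dummies.

Extend x by giving weight 1 to each pair consisting of a dummy and its class. This preserves (1). All rates below refer to the extended vector. For a dummy pair C, interpret π∨C as π.

**The update.** Given C, modify the configuration in three steps.

1. Apply Lemma 3 to the objects, obtaining the sets A_Q. Remove the deleted links of the closed gadgets.

2. Treat each open gadget independently. Let Q be its port set and A = A_Q.
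   - Choose σ uniformly and put Y = {z, a_{1σ₁}, a_{2σ₂}}. Apply Lemma 3 to x^Q and the hypertree {U₁, U₂, Y}, with input A. This gives the set I = {i : U_i is deleted} and a set A_Y. Put d = |A_Y| − 1.
   - Choose s uniformly. Apply Lemma 3 to the resulting fractional hypertree on Y (which depends on σ) and the hypertree {W, Z}, with input A_Y. This deletes d of these two links.
   - If |A| = 1, nothing was deleted. Forget (σ,s) and leave the gadget open. If |A| ≥ 2, close the gadget with setting (σ,s), keeping the undeleted links.

3. In each newly closed gadget with d = 0, *switch* s to 3 − s if this lowers the potential of its block.

A switch affects no other block. It preserves connectivity, because W and Z connect Y for either value of s. By Lemma 3(iii), the new configuration is (π∨C)-feasible. Its potential is therefore at least Ψ\*(π∨C). In particular, dummy pairs cannot lower the potential. So it suffices to prove

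$$\operatorname{rate}(\Psi_{\rm old}-\Psi_{\rm new})\ge\mathrm{opt}(\pi). \tag{2}$$

**Accounting by blocks.** Consider an edge of a closed block with load n ≥ 1. If j of its links are deleted, its potential falls by c_e(H(n) − H(n−j)) ≥ c_e·j/n. Every link is deleted at rate 1, so j has rate n. The edge therefore contributes at least c_e to (2).

Lemma 6 below shows that an open block contributes at least its total length.

The edges of the open blocks and the positive-load edges of the closed blocks map to a network connecting R/π. Their total length is thus at least opt(π), which proves (2). ∎

## 5. The open gadget

**Lemma 6.** In the update above, the potential of each open block decreases at rate at least the total length of the block.

*Proof.* Fix the gadget. Let X be the set of deleted Z-links of other gadgets. Given A, the gadget's own choices in step 2 are independent of X. Also, for each fixed (σ,s), every link that uses its block is deleted at rate 1.

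By Lemma 3(ii), |I| + d = |A| − 1. So the undeleted links form a forest on the five ports with |A| components. By Lemma 3(iii),

$$\text{each of these components contains exactly one port of }A. \tag{3}$$

### Step 1: the surplus

For n ≥ 1 and 0 ≤ j ≤ n, put

$$\operatorname{ex}(n,j)=H(n)-H(n-j)-\frac jn=\sum_{i=0}^{j-1}\Bigl(\frac1{n-i}-\frac1n\Bigr)\ge0 .$$

We will use the bounds

$$\operatorname{ex}(n,j)\ge\frac1{n-1}-\frac1n\ \ (j\ge2),\qquad\quad \frac1{n-j+1}-\operatorname{ex}(n,j)\le\frac1n\ \ (\text{all }j). \tag{4}$$

Let n_e be the load of e under the sampled setting, before any deletion. Let j_e be the number of its links that are deleted. Define the *surplus*

S = Σ_e c_e·ex(n_e, j_e) + (the saving from the switch, if one is made).

Then S ≥ 0. Given A and X, the expected decrease of the block's potential is

- at least E[Σ_e c_e j_e/n_e] if |A| = 1;
- exactly E[Σ_e c_e j_e/n_e + S] − β if |A| ≥ 2.

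The rate of Σ_e c_e j_e/n_e is the length of the block. So it remains to prove

$$\operatorname{rate}\bigl((S-\beta)\cdot[\,|A|\ge2\,]\bigr)\ge0. \tag{5}$$

### Step 2: notation and minimality

For each leg define

$$\lambda_{ij}(n)=\sum_{e\in L_{ij}}\frac{c_e}{p_e+n},\qquad \kappa_{ij}=\lambda_{ij}(2)-\lambda_{ij}(3),\qquad \kappa'_{ij}=\lambda_{ij}(1)-\lambda_{ij}(2).$$

Compare these sums edge by edge, using p_e = 0 on the first edge. This gives

$$\kappa_{ij}\ge\ell_{ij}/6,\qquad \kappa'_{ij}\ge\kappa_{ij}+\ell_{ij}/6. \tag{6}$$

When σ is understood, a single subscript i on L, ℓ, λ, κ or κ′ stands for the pair (i,σ_i). We write i′ = 3 − i.

The link U_i uses both legs below u_i. The link W uses L₁, L₂, vu₁ and vu₂. Within the block, Z uses yv, vu_s and L_s. Hence

$$\Phi(\sigma,s)=\text{const}+\lambda_1(2)+\lambda_2(2)+\lambda_s(3)+m_s/2, \tag{7}$$

where the constant does not depend on the setting.

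Let r(σ,s) be Φ(σ,s) minus the potential of the open block. Closing the gadget with all links present preserves π-feasibility and changes no other block. Since our configuration has minimum potential,

$$r(\sigma,s)\ge0,\qquad\text{and by definition}\qquad\sum_{\sigma,s}r(\sigma,s)=8\beta. \tag{8}$$

For each σ and i, define

$$\Gamma_i(\sigma)=\lambda_i(2)+\frac{m_i}2-\lambda_{i'}(2)-\frac{m_{i'}}2+\frac{\ell_{i'}}6 .$$

By (7), Γ_i = r(σ,i) − r(σ,i′) + κ_i − κ_{i′} + ℓ_{i′}/6. With (6) and (8), we obtain

$$\Gamma_i\le r(\sigma,i)+\kappa_i,\qquad \Gamma_1+\Gamma_2=\frac{\ell_1+\ell_2}6\le\kappa_1+\kappa_2. \tag{9}$$

### Step 3: lower bounds on the surplus

Fix A with |A| ≥ 2, and fix X. For each of the four values of σ, fix a possible outcome (I, A_Y). Let g(σ) be the **sum over s = 1, 2** of the expected surplus, conditional on these data, on σ and on s. Always g(σ) ≥ 0. We need four further bounds.

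**(a) If d ≥ 1, then g ≥ Σ_{i∈I} κ_i.** Let i ∈ I and consider s = i. Every edge of L_i has load p_e + 3. It loses U_i and at least one of W, Z. By (4), the surplus is at least κ_i.

**(b) If d = 2, then g ≥ κ₁ + κ₂.** For s = i, every edge of L_i loses both W and Z. The same calculation applies.

**(c) If U₁ and W are deleted for both values of s, then g ≥ κ₁ + κ′₁.** Every edge of L₁ loses at least two links. Its load is p_e + 3 for s = 1 and p_e + 2 for s = 2. Apply (4) in both cases.

**(d) If d = 0 and i ∈ I, then g ≥ Γ_i − ℓ_{i′}/6. If moreover I = {i}, then g ≥ Γ_i.** Consider s = i. The surplus is at least what it would be if the switch were forced.

After the deletions, each edge of L_i has load at most p_e + 2. So moving Z off vu_i and L_i saves at least m_i/2 + λ_i(2).

Moving Z onto vu_{i′} costs m_{i′}/2. On an edge of L_{i′}, where n_e = p_e + 2, it costs c_e/(n_e − j_e + 1). By (4), this cost minus the edge's own term c_e·ex(n_e, j_e) is at most c_e/(p_e + 2). Summing gives the first bound.

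If I = {i}, the first edge of L_{i′} loses no link. Its cost is then ℓ_{i′}/3, whereas we allowed ℓ_{i′}/2. This gives the second bound.

### Step 4: the key inequality

Put δ(σ) = Σ_{i∈I} Γ_i(σ) − g(σ), where I is the outcome fixed for σ. We claim that

$$\sum_\sigma\delta(\sigma)\le8\beta\,(|A|-2). \tag{10}$$

Suppose |A| = 2. For each σ, either I = ∅, or I = {i} and d = 0. In both cases δ(σ) ≤ 0, using (d) in the second.

Now suppose |A| ≥ 3. It suffices to bound the sum by 8β. Call σ *bad* if I = {1,2} and d = 0. If σ is not bad and I ≠ ∅, then d ≥ 1. So for σ that is not bad, (a) and (9) give

$$\delta(\sigma)\le r(\sigma,i)\ \text{ if }I=\{i\},\qquad\delta(\sigma)\le0\ \text{ otherwise}. \tag{11}$$

If no σ is bad, (8) completes the proof of (10).

Otherwise |A| = 3. Relabel the legs so that σ = 11 is bad. Deleting U_i isolates the port a_{i,3−σ_i}, and by (3) that port must lie in A. Hence A contains a₁₂ and a₂₂. Up to exchanging the two sides, its third element is z or a₁₁.

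*Case A = {a₁₂, a₂₂, z}.* Here U_i can be deleted only when σ_i = 1. In particular, σ = 22 has I = ∅ and d = 2. By (9), (11) and (b),

- δ(11) ≤ κ₁₁ + κ₂₁,
- δ(12) ≤ r(12,1),
- δ(21) ≤ r(21,2),
- δ(22) ≤ −κ₁₂ − κ₂₂.

Substituting (7) verifies the identity

$$\kappa_{11}+\kappa_{21}-\kappa_{12}-\kappa_{22}=r(11,1)+r(11,2)+r(12,2)+r(21,1)-2r(12,1)-2r(21,2).$$

So Σδ is at most a linear combination of the r(σ,s) in which every coefficient is at most 1. By (8), Σδ ≤ 8β.

*Case A = {a₁₂, a₂₂, a₁₁}.* By (3), for every setting, U₁ is deleted because both its ends lie in A. Also Z is not deleted, because z ∉ A. There are two possibilities for each σ.

- If I = {1}, then W is deleted for both values of s. By (c) and (9), δ(σ) ≤ r(σ,1) − κ′₁.
- If I = {1,2}, then (d) with i = 2 gives δ(σ) ≤ Γ₁ + ℓ₁/6. By (9) and (6), δ(σ) ≤ r(σ,1) + κ′₁.

The second possibility requires σ₂ = 1, since a₂₁ ∉ A. Moreover, κ′₁ depends only on σ₁. So for each σ₁, the two κ′ terms sum to at most zero. Hence Σδ ≤ Σ_σ r(σ,1) ≤ 8β. This proves (10).

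### Step 5: taking rates

We may draw an outcome (I, A_Y) for each of the four values of σ in advance, and then use the one belonging to the sampled σ. Given A, X and these outcomes, E[S] = (1/8) Σ_σ g(σ).

For each σ, the event i ∈ I has rate 1, and it occurs only when |A| ≥ 2. Therefore (10) gives

$$\operatorname{rate}\bigl(S\cdot[\,|A|\ge2\,]\bigr)\ \ge\ \frac18\sum_\sigma\bigl(\Gamma_1(\sigma)+\Gamma_2(\sigma)\bigr)-\beta\operatorname{rate}\bigl((|A|-2)^+\bigr).$$

By (9), the first term on the right equals Σ_{ij} ℓ_{ij}/24 = 4β. Since x^Q is a fractional hypertree on five ports, rate(|A| − 1) = 4. Hence rate((|A| − 2)⁺) = 4 − rate(|A| ≥ 2).

The right side thus equals β·rate(|A| ≥ 2), which is (5). ∎

This completes the proof of Theorem 1.

## 6. Proof of Theorem 2

### The case b = 1

Let opt₃(π) be the minimum cost of a hypertree on R/π whose sets have size at most three. Such a hypertree can be found in polynomial time: Prömel and Steger [PS] reduce the problem to weighted linear matroid parity, which Iwata and Kobayashi [IK] solve.

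Run IRR. At every partition π that it reaches, form a candidate solution from the edges bought so far and a completion of cost opt₃(π). Output the cheapest candidate. Finishing with an exact matching computation is a familiar idea in unweighted set cover [GHY].

**Charging.** Splitting an optimal tree at its terminals gives stars. We view a terminal–terminal edge as a star with one extra edge of length zero. In a star with j + 1 edges, call a cheapest edge the *hub* and the others *spokes*. Each spoke together with the hub forms a link between two terminals.

These links form a spanning tree on R. In each round, delete links by Lemma 3. The remaining links always form a spanning tree on R/π.

Let J be the number of remaining links of a star. We bound opt(π) by paying for each remaining spoke once and for each hub min(J,1) times. Pairing the links within each star, we bound opt₃(π) by paying for each remaining spoke once and for each hub ⌈J/2⌉ times.

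For the analysis, let each round last an exponential time with parameter Σ_C x_C. Each remaining link is then deleted at rate 1 in continuous time. The expected cost accrues at rate at most ρ_k·opt(π).

Consider the candidate at time τ = ln 2 + η, where η is an independent exponential variable with parameter 3/5. Its expected cost is at most ρ_k times a weighted sum of the edge costs of the optimal tree, with the following weights.

- A spoke has an exponential lifetime ζ of mean 1. Its weight is E min(ζ,τ) + Pr[ζ > τ] = 1.
- A hub has weight

$$F=\mathbb E\Bigl[\int_0^\tau\min(J_t,1)\,dt+\lceil J_\tau/2\rceil\Bigr],\qquad J_0=j.$$

The hub carries at most a 1/(j+1) fraction of the cost of its star. So it suffices to prove

$$F\le1+0.205\,(j+1). \tag{12}$$

**Concave functions of J.** Let φ be concave. When J = i ≥ 1, deleting l links lowers φ(J) by at least l(φ(i) − φ(i−1)). So the drift of φ(J) is at most −i(φ(i) − φ(i−1)).

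The function φ_u(i) = E φ(Bin(i, e^{−u})) is also concave in i, and it satisfies ∂_u φ_u(i) = −i(φ_u(i) − φ_u(i−1)). Hence φ_{t−u}(J_u), for 0 ≤ u ≤ t, is a supermartingale. This gives

$$\mathbb E\,\varphi(J_t)\le\mathbb E\,\varphi\bigl(\mathrm{Bin}(j,e^{-t})\bigr). \tag{13}$$

**After time ln 2.** Define a concave function f by

f(0) = 0, f(1) = 1, f(2) = 1.385, and f(i) = 0.281i + 0.923 for i ≥ 3.

For all i ≥ 1,

$$i\bigl(f(i)-f(i-1)\bigr)+\tfrac35f(i)\ \ge\ 1+\tfrac35\lceil i/2\rceil. \tag{14}$$

Indeed, for i = 1, 2, 3, 4 the left side is 1.6, 1.601, 2.2026, 2.3522. For i ≥ 5 it is 0.4496i + 0.5538, which is at least 0.3i + 1.3.

Consider the weight accumulated by the hub since time ln 2, plus f(J_t) as long as t < τ. By (14), this process has nonpositive drift. So the expected weight accumulated after time ln 2, including the final term ⌈J_τ/2⌉, is at most E f(J_{ln 2}).

**The total.** Applying (13) to min(·,1) and to f gives

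$$F\le\sum_{i=1}^j\frac{2^{-i}}i+0.1405j+0.923-2^{-j}\Bigl(0.923+0.204j+0.1\binom j2\Bigr).$$

| j | 1 | 2 | 3 | 4 | 5 | 6 |
|---|---|---|---|---|---|---|
| Bound on F, rounded up | 1 | 1.472 | 1.782 | 2.022 | 2.223 | 2.401 |
| 1 + 0.205(j+1) | 1.410 | 1.615 | 1.820 | 2.025 | 2.230 | 2.435 |

For j ≥ 7 we have F ≤ ln 2 + 0.923 + 0.1405j ≤ 1.205 + 0.205j. This proves (12), and hence the ratio 1.205·ρ_k.

### The case b ≤ 4

Split an optimal tree into full components at its terminals, and suppress Steiner vertices of degree two. Each component has at most four Steiner vertices. If there are any, they form a star or a four-vertex path.

Choose an edge e₀ in each component: an edge at the centre of the star, the middle edge of the path, or the only edge if there are no Steiner vertices. Orient all other edges away from e₀. Each edge then has at most two Steiner vertices above it.

Let each Steiner vertex mark a uniformly random child edge. As in Lemma 4, the unmarked edges define links, and these form a spanning tree on R. By the accounting for closed blocks in Section 4, IRR has expected cost at most ρ_k Σ_e c_e E H(n_e), where n_e is the initial load of e.

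Suppose e has two Steiner vertices above it, the lower with d ≥ 2 children and the upper with d′ ≥ 2. Its load is 1 if e is unmarked, d + d′ − 1 if e and its parent edge are both marked, and d otherwise. Thus

$$\mathbb E\,H(n_e)=1+\frac1d\Bigl(H(d)-1+\frac{H(d+d'-1)-H(d)}{d'}\Bigr).$$

The inner fraction is at most (H(d′+1) − 3/2)/d′, whose maximum is 47/240, attained at d′ = 4. The maximum of (H(d) − 1 + 47/240)/d is 167/480, attained at d = 2. So E H(n_e) ≤ 647/480.

If e has only one Steiner vertex above it, the inner fraction is absent. The edge e₀ has load 1. Hence the ratio is at most (647/480)·ρ_k. Choosing k large completes the proof of Theorem 2. ∎
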